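\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{stp}{Step}
\numberwithin{equation}{section}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\vp}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Property (T) and fixed points in\\ non-commutative $L_p$-spaces for $0<p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is no $0<p<2$ for which Kazhdan's property (T) implies the fixed point property on non-commutative $L_p$-spaces. The counterexamples act on the $L_p$-space of the hyperfinite ${\rm II}_1$ factor, and the groups may be taken hyperbolic. The proof rests on a lower Khintchine inequality at the exponent $0$, obtained by extrapolation. The same construction shows that every $q>2$ is the critical exponent of a finitely generated group for actions on ordinary $L_p$-spaces. Finally, we prove that Kazhdan groups do have fixed points for the usual isometric actions on the Schatten classes, for all $0<p<2$.
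\end{abstract}

2020 MSC 22D55, 46L52, 46B09, 20F65

\bigskip

By the theorem of Delorme and Guichardet, a countable group $G$ has Kazhdan's property (T) iff each of its affine isometric actions on a Hilbert space has a fixed point, see \cite{BHV}. Such an action, on any Banach or quasi-Banach space, has the form
$$g\cdot \xi=\pi(g)\xi+b(g),$$
where $\pi$ is a representation by linear isometries and $b$ is a cocycle, i.e. $b(gh)=b(g)+\pi(g)b(h)$. One says that $G$ has $FL_p$ if all its affine isometric actions on ordinary (real, separable) $L_p$-spaces have a fixed point.

Bader, Furman, Gelander and Monod \cite{BFGM} proved that (T) implies $FL_p$ for $1<p\le 2$. For $0<p\le 1$ the orbits are still bounded, see \cite{CDH}. The reason is that $\|\xi-\xi'\|_p^p$ is a kernel of negative type when $p\le2$. By an argument of Fisher and Margulis, also in \cite{BFGM}, the fixed point property persists on an interval to the right of $2$ which depends on $G$. It fails for large $p$ if $G$ is infinite and hyperbolic \cite{BP,Yu}. Later Marrakchi and de la Salle \cite{MS}, answering a question from \cite{CDH}, showed that each $G$ has a critical exponent $p_G\in[0,\infty]$: it acts with unbounded orbits on some $L_p$-space iff $p\ge p_G$.

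Part of this theory is known for the non-commutative spaces $L_p(M)$, where $M$ is a von Neumann algebra. Olivier \cite{Ol} proved that for $1<p<\infty$ the linear isometric representations of a Kazhdan group on $L_p(M)$ have a spectral gap, and that higher rank lattices have fixed points in $L_p(M)$. By \cite{MS}, a Kazhdan group has bounded orbits in $L_p(M)$ when $p>2$ and $\pi$ comes from a state preserving action on $M$. The kernel of negative type, however, is lost. To our knowledge the basic question had remained open: \emph{does (T) imply the fixed point property on non-commutative $L_p$-spaces for $1<p<2$?} A non-commutative version of the theorem on $p_G$, a matter discussed in \cite{MS}, would have given a positive answer.

We show that the answer is negative for every $p<2$. Given $p_0<2$, we construct a Kazhdan group acting on $L_p(R)$ for all $0<p\le p_0$, where $R$ is the hyperfinite ${\rm II}_1$ factor, so that one element acts as a non-zero translation. The linear part consists of trace preserving automorphisms (Theorem \ref{main}).

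One step of our proof parallels the extrapolation by which Pisier and Ricard \cite{PR}, continuing \cite{Ma,P2}, proved the non-commutative Khintchine inequalities for $p<1$. They observe that a lower Khintchine inequality descends to exponents where convexity and duality are missing, provided one has a H\"older type estimate, however weak, whose error term can be absorbed. In \S\ref{s1} we use a similar absorption at the exponent $0$, for a chaos of degree two with coefficients in the circle. In that setting the H\"older type estimate is elementary. The result is an inequality satisfied by all isometric actions of abelian groups on Hilbert spaces, and violated by the Schatten norms. In \S\ref{s2} we build a Kazhdan group around this discrepancy.

In \S\ref{s3} we apply the same construction to ordinary $L_p$-spaces and show that $p_G$ takes every value in $(2,\infty)$. We know of no earlier Kazhdan groups with $p_G$ arbitrarily close to $2$. Thus, for $1<p<\infty$, property (T) forces fixed points in all commutative $L_p$-spaces iff $p\le2$, and in all non-commutative ones iff $p=2$.

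In \S\ref{s4} we use the H\"older estimate of \cite{PR} for the Mazur maps to obtain a positive result for the Schatten classes $S_p$, $0<p<2$. This settles the question for all separable factors that are infinite or injective.

We will need a few facts from \cite{FK} on the algebra $L_0(R)$ of operators affiliated with $R$. Each $y\in L_0(R)$ has a singular value function $\mu(y):t\mapsto\mu_t(y)$, which vanishes for $t\ge1$ and satisfies
\begin{equation}\label{mu}
\|y\|_p^p=\int_0^1\mu_t(y)^p\,dt,\qquad \mu_t(y+y')\le\mu_{t/2}(y)+\mu_{t/2}(y').
\end{equation}
Recall also that in a uniformly convex Banach space, a group of isometries with a bounded orbit has a fixed point, and a non-empty closed convex set has a unique point nearest to any given point.

\section{Extrapolation to the case $\pmb{p=0}$}\label{s1}

Let $V$ be an abelian group, written additively, and let $2\le r<\infty$. By an \emph{$L_r$-length} on $V$ we mean a function
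$$\rho(y)=\|y\cdot\xi-\xi\|,$$
where $V$ acts by affine isometries on a real $L_r$-space and $\xi$ is a point of that space. Then $\rho(-y)=\rho(y)$ and $\rho(y+y')\le\rho(y)+\rho(y')$. No homogeneity is assumed.

Let $\vp_i,\vp'_j,\delta_i,\delta'_j$ $(1\le i,j\le m)$ be independent random variables. The $\vp_i,\vp_j'$ are uniform signs. The $\delta_i,\delta'_j$ take the values $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$.

\begin{thm}\label{alpha}
Let $\rho$ be an $L_2$-length on $V$. For any $z_{ij}\in V$ and any signs $h_{ij}=\pm1$,
\begin{equation}\label{ealpha}
\E\,\rho\Big(\sum_{i,j}\vp_i\vp'_jh_{ij}z_{ij}\Big)^2\le160^2\ \E\,\rho\Big(\sum_{i,j}\delta_i\delta'_jz_{ij}\Big)^2.
\end{equation}
\end{thm}

Put $\psi(\theta)=\sin^2(\theta/2)$. We have $\psi(\theta)\le\min\{1,\theta^2\}$ for all real $\theta$, and $\psi(\theta)\ge\theta^2/\pi^2$ for $|\theta|\le\pi$. The theorem will follow from a lower Khintchine inequality for this bounded gauge:
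\[
(K_0)\qquad \forall\,\theta_{ij}\in[-\pi,\pi]\qquad
\min\Big\{1,\sum_{i,j}\theta_{ij}^2\Big\}\le160^2\ \E\,\psi\Big(\sum_{i,j}\delta_i\delta'_j\theta_{ij}\Big).
\]

\begin{proof}[Proof of $(K_0)$]
With a single index one can compute. The characteristic function of $\delta_j$ is $1-\psi$, so for any real numbers $\theta_j$
\begin{equation}\label{one}
\E\,\psi\Big(\sum_j\delta_j\theta_j\Big)=\frac12\Big(1-\prod_j\big(1-\psi(\theta_j)\big)\Big)\ge\frac14\min\Big\{1,\sum_j\psi(\theta_j)\Big\}.
\end{equation}
Now let
$$Z_i=\psi\Big(\sum_j\delta'_j\theta_{ij}\Big),\qquad a_i=\min\Big\{1,\sum_j\theta_{ij}^2\Big\},\qquad Z=\sum_iZ_i,\qquad a=\sum_ia_i.$$
We may assume $a>0$. As in \cite[\S1]{PR}, there are three steps: a lower bound at an intermediate exponent, an upper bound at the exponent $2$, and a weak H\"older inequality.

\begin{stp} We have $a\le40\,\|Z\|_1$. Indeed, $\E Z_i\ge a_i/(4\pi^2)$ by \eqref{one}.
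\end{stp}

\begin{stp} We have $\|Z\|_2\le a$. Indeed, expanding gives $\E(\sum_j\delta_j'\theta_{ij})^4\le(\sum_j\theta_{ij}^2)^2$, and hence $\|Z_i\|_2\le a_i$.
\end{stp}

\begin{stp} For any $T>0$ we have $\|Z\|_1\le T^{-1}\|Z\|_2^2+\max\{1,T\}\,\E\min\{1,Z\}$. This is the integral of the pointwise bound $Z\le Z^2/T+\min\{Z,T\}$.
\end{stp}

With $T=80a$, the three steps give
$$a\le\frac a2+40\cdot80\,\max\{1,a\}\,\E\min\{1,Z\}.$$
Absorbing the first term, we find $\min\{1,a\}\le80^2\,\E\min\{1,Z\}$. By \eqref{one}, applied conditionally on $(\delta_j')$, we have $\E\min\{1,Z\}\le4\,\E\psi(\sum\delta_i\delta_j'\theta_{ij})$. Since $a\ge\min\{1,\sum\theta_{ij}^2\}$, this proves $(K_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alpha}]
Let $\chi$ be a character of $V$, and let $\theta_{ij}\in[-\pi,\pi]$ be an argument of $\chi(z_{ij})$. For integers $n_{ij}$ we have $1-\Re\chi(\sum n_{ij}z_{ij})=2\psi(\sum n_{ij}\theta_{ij})$. The variables $\vp_i\vp_j'h_{ij}$ are orthonormal, so
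$$\E\,\psi\Big(\sum\vp_i\vp'_jh_{ij}\theta_{ij}\Big)\le\min\Big\{1,\sum\theta_{ij}^2\Big\}.$$
Hence $(K_0)$ gives \eqref{ealpha} with $1-\Re\chi$ in place of $\rho^2$. By Schoenberg's theorem $e^{-t\rho^2}$ is positive definite for $t>0$. By Bochner's theorem, $1-e^{-t\rho^2}$ is then an average of functions $1-\Re\chi$, so it satisfies the same inequality. We divide by $t$ and let $t\to0$.
\end{proof}

\begin{rem}\label{had}
For scalar variables, Step 3 is the classical argument of Paley and Zygmund. When $\rho$ is a norm, \eqref{ealpha} is a form of Pisier's property $(\alpha)$ \cite{P1}, which is well known to fail in $S_p$ for $p\ne 2$. Indeed, let $z_{ij}=e_{ij}$ be the matrix units and let $h=[h_{ij}]$ be a Hadamard matrix, so that $h^*h=m1$. The matrix on the left of \eqref{ealpha} has $S_p$-norm $m^{\frac12+\frac1p}$, while the one on the right has rank at most one and norm at most $m$. For $p<2$ the ratio is unbounded.
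\end{rem}

\section{The non-commutative case $\pmb{0<p<2}$}\label{s2}

Here is our main result.

\begin{thm}\label{main}
Let $1\le p_0<2$. There are a finitely generated group $G$ with property {\rm(T)} and an element $g_0\in G$ with the following properties.
\begin{itemize}
\item[\rm(i)] There are an action $\sigma$ of $G$ by trace preserving automorphisms of $R$ and a cocycle $b:G\to L_{p_0}(R)$ such that $\sigma_{g_0}={\rm id}$ and $b(g_0)\neq0$. Thus, for every $0<p\le p_0$, the affine isometric action $g\cdot\xi=\sigma_g(\xi)+b(g)$ on $L_p(R)$ has unbounded orbits.
\item[\rm(ii)] For every $0<p\le p_0$, $G$ acts on $L_p(B(\ell_2)\bar\otimes R)$ by maps $\xi\mapsto U_g\xi U_g'^*+b'(g)$, where $U,U'$ are unitary representations in $B(\ell_2)\bar\otimes R$, $U_{g_0}=U'_{g_0}=1$ and $b'(g_0)\ne0$.
\end{itemize}
\end{thm}

Note that the action in (i) has no fixed point even in $L_0(R)$.

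\begin{cor}
The group in Theorem \ref{main} may be taken Gromov hyperbolic.
\end{cor}

\begin{proof}
The actions lift to any group mapping onto $G$. By Shalom \cite{Sh}, $G$ is a quotient of a finitely presented Kazhdan group. By Ollivier and Wise \cite{OW}, any finitely presented group is the quotient of a hyperbolic group by a normal subgroup with (T). Finally (T) is stable under extensions. (This combination was noticed by Cornulier.)
\end{proof}

\begin{rem}
Let us first describe the plan. Take $p_0<q<2$ and $x\in L_{p_0}(R)$ with $\mu_t(x)=t^{-1/q}$. Up to unitaries on both sides, $x$ majorizes an element of the form $(\text{rank one})\otimes z$ such that $h\otimes z$ majorizes $m^{\frac1q-\frac12}x$. By Theorem \ref{alpha}, an $L_2$-length invariant under left and right unitaries is therefore bounded on the multiples of $x$, although the $L_p$-norm is not.

We would like to take $G=V\rtimes L$, where $L$ is a Kazhdan group of linear isometries containing the necessary unitaries and $V$ is the group generated by $Lx$. Such an $L$ is easy to get by induction, but then $V$ is a direct sum, and counting non-zero coordinates gives an unbounded function of negative type. To prevent this, we spread $x$ over an infinite set $A$ and arrange that $L$ is generated by elements mapping the relevant subgroup of $V$ into itself.
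\end{rem}

We present the construction in a form that will serve again in \S\ref{s3}. Let
$$\Gamma=SL_3(\Z),\qquad\Omega=\Z^3,\qquad A=\{1,2,3,\ldots\}^3\subset\Omega.$$
By \cite[Theorem B]{BFGM}, $\Gamma$ has $FL_r$ for all $1<r<\infty$. The semigroup $\Gamma_+\subset\Gamma$ of matrices with non-negative entries generates $\Gamma$ and maps $A$ into itself, while $\gamma_0=\diag(-1,-1,1)$ maps $A$ off itself. For $\omega\in A$, let $w_\omega<1$ be the largest integral power of $2$ not exceeding $\|\omega\|_2^{-4}$. Then
\begin{equation}\label{w}
\sum_{\omega\in A}w_\omega<\infty,\qquad w_\omega\le2\|\gamma\|^4\,w_{\gamma\omega}\quad(\gamma\in\Gamma_+,\ \omega\in A).
\end{equation}
On any product indexed by $\Omega$, the group $\Gamma$ acts by $(\gamma y)_\omega=y_{\gamma^{-1}\omega}$.

Let $\cl D$ be a group acting linearly on a vector space $E$, so that $\cl D^\Omega$ acts on $E^\Omega$ coordinatewise. Fix $x\in E^\Omega$ vanishing off $A$, and a bounded set $J\subset[2,\infty)$. For a subgroup $H\subset\cl D^\Omega$, let $V(H)$ be the additive group generated by $Hx$.

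We say that $y\in E^\Omega$ is \emph{$C$-controlled} if there is a countable set $F_y\subset\cl D^\Omega$ such that, for every countable subgroup $H\supset F_y$, we have $y\in V(H)$ and
$$\rho(y)\le C\rho(x)$$
for all $r\in J$ and all $H$-invariant $L_r$-lengths $\rho$ on $V(H)$. We say that $x$ is \emph{$J$-dominant} if, for some $C$, all the elements of $V(\cl D^\Omega)\cup\Gamma_+x$ are $C$-controlled.

\begin{prop}\label{machine}
Let $x$ be $J$-dominant. There are a finitely generated group $L$, an action of $L$ on a countable set $I\supset\Omega$ and a map $c:L\times I\to\cl D$ with $c(ll',i)=c(l,l'i)c(l',i)$, for which the following holds. Let $L$ act on $E^I$ by
$$(ly)_{li}=c(l,i)y_i.$$
Extend $x$ by zero to $I$, and let $V\subset E^I$ be the additive group generated by $Lx$. Then the finitely generated group $G=V\rtimes L$ has $FL_r$ for all $r\in J$.
\end{prop}

We need two lemmas. For $r=2$, the first one is a special case of the theorem of Ershov and Jaikin-Zapirain \cite{EJ}. The method of angles goes back to \cite{DJ}, and was carried over to Banach spaces by Oppenheim \cite{Op}. We include a proof of the form we use. We write $EL_3(\cl A)$ for the group generated by the elementary matrices $E_{ij}(a)=1+ae_{ij}$, where $i\ne j$ and $a\in\cl A$.

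\begin{lem}\label{el}
Let $2\le r<\infty$ and let $\kappa\ge128^r$ be a prime. For every finitely generated unital associative $\F_\kappa$-algebra $\cl A$, the group $EL_3(\cl A)$ is finitely generated and has $FL_r$.
\end{lem}

\begin{proof}
Let $S\ni1$ be a finite dimensional subspace generating $\cl A$. For distinct $i,j,k$ we have $[E_{ij}(a),E_{jk}(a')]=E_{ik}(aa')$. Hence the finite groups $X_1=E_{12}(S)$, $X_2=E_{23}(S)$, $X_3=E_{31}(S)$ generate $EL_3(\cl A)$. Any two of them generate a finite group $X_{ij}$, in which commutators are central and of order $1$ or $\kappa$. Let $m_i,m_{ij}$ be the uniform probabilities on $X_i,X_{ij}$, and put $\nu=m_i*m_j-m_{ij}$ for $i\neq j$.

Consider an irreducible unitary representation of $X_{ij}$. If it kills the commutators, it kills $\nu$. Otherwise it kills $m_{ij}$, and the images of $X_i$ and $X_j$ contain unitaries $u,v$ with $uv=\lambda vu$, where $\lambda$ is a primitive $\kappa$-th root of $1$. Let $\xi,\xi'$ be unit vectors with $u\xi=\xi$ and $v\xi'=\xi'$. The vectors $v^k\xi$ $(0\le k<\kappa)$ are orthonormal and have the same scalar product with $\xi'$, so $|\langle\xi,\xi'\rangle|\le\kappa^{-1/2}$. Thus $\nu$ has norm at most $\kappa^{-1/2}$ in every unitary representation.

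By interpolation, $\nu$ has norm at most $2\kappa^{-1/r}\le\frac1{64}$ in the right regular representation on $\ell_r(X_{ij})$. The same bound holds in any isometric representation $\pi$ on an $L_r$-space, by Fubini's theorem and the embedding $\xi\mapsto(\pi(g)\xi)_{g\in X_{ij}}$.

Now take an affine isometric action of $EL_3(\cl A)$ on $L_r$. Let $P_i,P_{ij}$ be the averages over $X_i,X_{ij}$. These are $1$-Lipschitz retractions onto the sets of fixed points. Taking $P_{ij}\xi$ as origin, we get
$$\|P_iP_j\xi-P_{ij}\xi\|\le\tfrac1{64}\|\xi-P_{ij}\xi\|.$$
Let $d_i(\xi)=\|\xi-P_i\xi\|$ and $d=\max_id_i$. Since $\|\xi-P_iP_j\xi\|\le2d(\xi)$, it follows that $\|\xi-P_{ij}\xi\|\le4d(\xi)$, and so $\|P_iP_j\xi-P_jP_i\xi\|\le d(\xi)/8$. Therefore
$$d_j(P_j\xi)=0,\qquad d_i(P_j\xi)\le d_i(\xi)+d(\xi)/8.$$
In particular $d\le2d(\xi)$ at the points $P_1\xi$ and $P_2P_1\xi$. For $P=P_3P_2P_1$ we deduce $d(P\xi)\le d(\xi)/2$ and $\|P\xi-\xi\|\le5d(\xi)$. So $P^n\xi$ converges to a point where $d=0$, which is a fixed point.
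\end{proof}

The second lemma is an equivariant form of the classical coding of a countable ring inside a finitely generated one.

\begin{lem}\label{over}
Let $D$ be a countable group and $H\subset D^\Omega$ a countable subgroup. There are a countable group $K\supset D$ and a finitely generated $\Gamma$-invariant subgroup $N\subset K^\Omega$ containing $H$, such that $N$ has $FL_r$ for all $r\in J$ and is generated by elements which equal $1$ either on $A$ or on $\Omega\setminus A$.
\end{lem}

\begin{proof}
Fix a prime $\kappa\ge128^{\sup J}$ and let $W=\bigoplus_{n\in\Z}\F_\kappa[D]$. Let $s$ be the shift $n\mapsto n+1$ of the summands. For $d\in D$, let $a(d)$ be left translation by $d$ on the summands with $n\ge0$ and the identity on the others. Then $e(d)=a(d)sa(d)^{-1}s^{-1}$ is left translation by $d$ on the summand $n=0$ alone. We identify $D$ with a subgroup of $GL(W^3)$ by $d\mapsto\diag(e(d),1,1)$.

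Let $(t_n)_{n\in\Z}$ list the following elements of the algebra $\End(W)^\Omega$: the constants $s^{\pm1}$, the central idempotent $1_A$, and the functions $\omega\mapsto a(h_\omega)$ for $h\in H$. We claim that they lie in a finitely generated $\Gamma$-invariant unital subalgebra $\cl A$.

Let $Q=\Gamma\times\Z$. As $W$ has countably infinite dimension, we may fix an isomorphism $W\simeq\bigoplus_QW$. Let $\iota,\iota'\in\End(W)$ be the injection and the coordinate map of the summand indexed by the unit of $Q$. Let $\lambda(k)\in\End(W)$, $k\in Q$, permute the summands by left translation. Let $T(\omega)$ be the diagonal operator equal to $t_n(\gamma^{-1}\omega)$ on the summand $(\gamma,n)$. We take for $\cl A$ the algebra generated by $T$ and the constants $\iota,\iota',\lambda(k)$. It is finitely generated because $Q$ is, and the claim follows from
$$t_n=\iota'\lambda(1,n)^{-1}T\lambda(1,n)\iota,\qquad\gamma T=\lambda(\gamma,0)^{-1}T\lambda(\gamma,0).$$

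Let $N=EL_3(\cl A)\subset GL(W^3)^\Omega$, and let $K$ be generated by $D$ and the coordinates of the elements of $N$. The group $N$ is $\Gamma$-invariant and Lemma \ref{el} applies to it. By Whitehead's lemma, $\diag(u,u^{-1},1)\in N$ for every unit $u$ of $\cl A$. Since
$$\diag(usu^{-1}s^{-1},1)=\diag(u,u^{-1})\,\diag(s,s^{-1})\,\diag((su)^{-1},su),$$
we have $H\subset N$. Lastly, $E_{ij}(t)=E_{ij}(1_At)E_{ij}((1-1_A)t)$ for $t\in\cl A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{machine}]
We first choose the group $H$. Let $H_1$ be generated by the $\Gamma$-translates of the sets $F_{\gamma x}$, $\gamma\in\Gamma_+$. Let $H_{n+1}$ be generated by $H_n$ and the $\Gamma$-translates of the sets $F_y$, $y\in V(H_n)$. Then $H=\bigcup H_n$ is countable and $\Gamma$-invariant. Put $V_0=V(H)=\bigcup V(H_n)$. By construction,
\begin{equation}\label{bdd}
\text{for $r\in J$, every $H$-invariant $L_r$-length on $V_0$ is bounded.}
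\end{equation}
Moreover $\gamma V_0\subset V_0$ for $\gamma\in\Gamma_+$, because $\gamma(hx)=(\gamma h)(\gamma x)$ and $\gamma x\in V_0$.

Next we define $L$. Let $D\subset\cl D$ be generated by the coordinates of the elements of $H$. Take $K,N$ from Lemma \ref{over} and put $L=N\rtimes\Gamma$. This group acts on $\Omega\times K$ by
$$\gamma(\omega,k)=(\gamma\omega,k),\qquad g(\omega,k)=(\omega,g_\omega k)\qquad(\gamma\in\Gamma,\ g\in N),$$
and the action commutes with right multiplication by $D$. Let $I=\Omega\times K/D$, and identify $\Omega$ with $\Omega\times\{D\}$. Choose a representative $\tilde\imath\in\Omega\times K$ of each $i\in I$, with $\tilde\omega=(\omega,1)$. Define $c(l,i)\in D$ by $l\,\tilde\imath=\widetilde{li}\;c(l,i)$. The cocycle identity is immediate. On $E^\Omega\subset E^I$, the resulting actions of $H$ and $\Gamma$ are the original ones. In particular $V_0\subset V$.

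The main point is that $L$ is generated by
$$L_+=\{l\in L\mid lV_0\subset V_0\}.$$
Indeed, $L_+$ contains $\Gamma_+$, which generates $\Gamma$. It contains every $g\in N$ equal to $1$ on $A$, since such a $g$ fixes $V_0$ pointwise. If instead $g\in N$ equals $1$ off $A$, then $\gamma_0g\gamma_0^{-1}$ equals $1$ on $A$. By Lemma \ref{over} these elements generate $L$.

Now let $G$ act by affine isometries on $L_r$, with $r\in J$. The fixed points of $N$ form a non-empty $\Gamma$-invariant closed convex set. Its point $\xi$ nearest to a given fixed point of $\Gamma$ is fixed by $L$. The length $\rho(y)=\|y\cdot\xi-\xi\|$ on $V$ is then $L$-invariant. By \eqref{bdd}, the closed convex set $\cl F$ of fixed points of $V_0$ is non-empty. Let $\zeta$ be its point nearest to $\xi$.

We finish with a nearest point argument of Mautner type. Let $l\in L_+$. The set $l\cl F$ consists of the fixed points of the subgroup $lV_0\subset V_0$, so it contains $\zeta$. Its point nearest to $\xi=l\xi$ is $l\zeta$, and $\|l\zeta-\xi\|=\|\zeta-\xi\|$. By uniqueness, $l\zeta=\zeta$. Thus $\zeta$ is fixed by $L$ and by $x\in V_0$, which together generate $G$.
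\end{proof}

It remains to find a dominant vector. We use the following standard fact.

\begin{lem}\label{dom}
Let $y,y'\in L_0(R)$ with $\mu(y)\le\mu(y')$. Then $y=u_1y'v+u_2y'v$ for some unitaries $u_1,u_2,v\in R$.
\end{lem}

\begin{proof}
As $R$ is diffuse, there are trace preserving embeddings $j,j'$ of $L_\infty(0,1)$ into $R$ whose extensions to measurable functions satisfy $|y|=j(\mu(y))$ and $|y'|=j'(\mu(y'))$. For $k\in\Z$, let $\chi_k$ be the indicator of $\{2^k<\mu(y')\le2^{k+1}\}$. As $R$ is a finite factor, there is a unitary $v$ with $v^*j'(\chi_k)v=j(\chi_k)$ for all $k$. Then
$$y^*y\le\sum_k4^{k+1}j(\chi_k)\le4\,(y'v)^*(y'v).$$
Hence $y=ay'v$ with $a\in R$ and $\|a\|\le2$. Write $a=u|a|$ with $u$ unitary. Then $a$ is the sum of the two unitaries $u\big(|a|/2\pm i(1-|a|^2/4)^{1/2}\big)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E=L_0(R)$, and let $\cl D=U(R)\times U(R)$ act by $(u,v)y=uyv^*$. For $y,y'\in E^\Omega$, write $y\prec y'$ if $\mu(y_\omega)\le\mu(y'_\omega)$ for all $\omega$. By Lemma \ref{dom},
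\begin{equation}\label{two}
y\prec y'\ \Longrightarrow\ y=g_1y'+g_2y'\ \text{ for some }g_1,g_2\in\cl D^\Omega.
\end{equation}
Fix $p_0<q<2$. For $a,t>0$ put $f_a(t)=(a/t)^{1/q}1_{\{t<a\}}$, which increases with $a$. Choose $x\in E^\Omega$, vanishing off $A$, with
$$\mu(x_\omega)=f_{w_\omega}\qquad(\omega\in A).$$

We claim that $x$ is $\{2\}$-dominant. Let $\cl V$ be the set of $y\in E^\Omega$, vanishing off $A$, for which there is $B$ such that $\mu(y_\omega)\le f_{Bw_\omega}$ for all $\omega\in A$. Since $2f_a(t/2)\le f_{8a}(t)$, \eqref{mu} shows that $\cl V$ is a group. It contains $V(\cl D^\Omega)$, and by \eqref{w} it contains $\Gamma_+x$. So it suffices to control each $y\in\cl V$.

Given $y$ and $B$, let $m$ be a power of $2$ with
$$m\ge B\qquad\text{and}\qquad m^{\frac1q-\frac12}\ge B^{\frac1q}.$$
This is where $q<2$ is used. Let $h$ be an $m\times m$ Hadamard matrix, and identify $R$ with $M_m\otimes R$. For $\omega\in A$, choose $z_\omega\in L_0(R)$ with $\mu(z_\omega)=m^{-1}f_{mw_\omega}$ on $(0,1)$, and put $z_\omega=0$ off $A$. Let $z_{ij}=(e_{ij}\otimes z_\omega)_\omega\in E^\Omega$.

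For all values of the random variables, the matrix $[\delta_i\delta_j']$ has rank at most one and norm at most $m$, while $m^{-1/2}[\vp_i\vp_j'h_{ij}]$ is unitary. Hence for $0<t<1$ and $\omega\in A$
\begin{align*}
\mu_t([\delta_i\delta'_j]\otimes z_\omega)&\le m\,\mu_{mt}(z_\omega)\le f_{w_\omega}(t),\\
\mu_t([\vp_i\vp'_jh_{ij}]\otimes z_\omega)&=m^{-1/2}f_{mw_\omega}(t)\ge f_{Bw_\omega}(t).
\end{align*}
In other words,
$$\sum\delta_i\delta_j'z_{ij}\prec x\qquad\text{and}\qquad y\prec\sum\vp_i\vp'_jh_{ij}z_{ij}.$$
These are finitely many relations, and they include $z_{ij}\prec x$. Let $F_y$ consist of the elements $g_1,g_2$ that \eqref{two} provides for them. If $H\supset F_y$, then the $z_{ij}$, and hence $y$, belong to $V(H)$. If $\rho$ is an $H$-invariant $L_2$-length on $V(H)$, then Theorem \ref{alpha} gives
$$\rho(y)^2\le4\,\E\rho\Big(\sum\vp_i\vp'_jh_{ij}z_{ij}\Big)^2\le4\cdot160^2\,\E\rho\Big(\sum\delta_i\delta'_jz_{ij}\Big)^2\le640^2\rho(x)^2.$$
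This proves the claim.

Let $G=V\rtimes L$ be given by Proposition \ref{machine}. It has $FL_2$, hence (T). We take $g_0=x\in V$ and write $c(l,i)=(u_{l,i},v_{l,i})$. For $0<p\le p_0$ and $\omega\in A$ we have $\|x_\omega\|_p^p=w_\omega/(1-p/q)$. By \eqref{w}, it follows that $V\subset\ell_p(I;L_p(R))$.

To obtain (i), identify $R$ with the tracial tensor product $\bigotimes_{i\in I}M_2(R)$, and let $j_i$ be the inclusion of the $i$-th factor. The formula
$$\sigma_l(j_i(a))=j_{li}\big(\diag(u_{l,i},v_{l,i})\,a\,\diag(u_{l,i},v_{l,i})^*\big)$$
defines a trace preserving action of $L$. For $y\in\ell_{p_0}(I;L_{p_0}(R))$, put
$$\Phi(y)=\sum_{i\in I}j_i(e_{12}\otimes y_i).$$
Conjugation by $j_i(\diag(1,-1))$ changes the sign of the $i$-th term and fixes the others. Since $L_{p_0}(R)$ has type $p_0$ (see \cite{PX}), the series converges unconditionally in $L_{p_0}(R)$. Its terms have trace zero, so they are recovered from $\Phi(y)$ by conditional expectations, and $\Phi$ is injective. Clearly $\sigma_l\Phi(y)=\Phi(ly)$. Hence $\sigma_{(y,l)}=\sigma_l$ and $b(y,l)=\Phi(y)$ satisfy (i), because $L_{p_0}(R)\subset L_p(R)$.

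To obtain (ii), we work in $B(\ell_2(I))\bar\otimes R$ and set
$$U_{(y,l)}=\sum_ie_{li,i}\otimes u_{l,i},\qquad U'_{(y,l)}=\sum_ie_{li,i}\otimes v_{l,i},\qquad b'(y,l)=\sum_ie_{ii}\otimes y_i.$$
Then $U_{(0,l)}b'(y,1)U_{(0,l)}'^*=b'(ly,1)$, so these define an action with the required properties.
\end{proof}

\begin{rem}
The group has to depend on $p_0$. An ultraproduct of non-commutative $L_p$-spaces with $p\to2$ is a Hilbert space. So the argument of Fisher and Margulis (see \cite{BFGM}) gives, for each Kazhdan group, a neighbourhood of $2$ on which it has fixed points in all the spaces $L_p(M)$.
\end{rem}

\section{Critical exponents for ordinary $L_p$-spaces, $2<p<\infty$}\label{s3}

In this section we show that the properties $FL_p$, $2\le p<\infty$, are pairwise distinct. Theorem \ref{alpha} is replaced by the next lemma. Its proof adapts the smoothing argument used by Mendel and Naor \cite{MN} for metric cotype.

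\begin{lem}\label{cot}
Let $\rho$ be an $L_r$-length on $V$, with $2\le r<\infty$. Let $z_{ji}\in V$ $(1\le j\le m,\ 0\le i\le n)$ satisfy $z_{j0}=0$ and
$$\rho(z_{1i_1}+\cdots+z_{mi_m})\le B\qquad\text{for all }i_1,\ldots,i_m.$$
Then there is $j$ such that for all integers $k\ge1$
$$\rho\Big(k\sum_iz_{ji}\Big)\le2B+k\,n(n+1)\,m^{-1/r}B.$$
\end{lem}

\begin{proof}
Write $\rho(y)=\|y\cdot\xi-\xi\|$. Let $i_1,\ldots,i_m$ be independent and uniform in $\{0,\ldots,n\}$, and put
$$F=\Big(\sum_jz_{ji_j}\Big)\cdot\xi-\xi,\qquad\xi_j=\E\Big[\Big(\sum_{j'\ne j}z_{j'i_{j'}}\Big)\cdot\xi\Big].$$
Then $\|F\|\le B$ and $\|\xi_j-\xi\|\le B$. Fix $i\ge1$. The variables $\varphi_j=1_{\{i_j=i\}}-1_{\{i_j=0\}}$ are orthogonal and bounded by $1$. Since affine maps commute with averages,
$$z_{ji}\cdot\xi_j-\xi_j=(n+1)\,\E(\varphi_jF).$$
For a scalar variable $f$, Bessel's inequality and $r\ge2$ give $\sum_j|\E(\varphi_jf)|^r\le\E|f|^r$. Applying this pointwise to $F$ and integrating, we get
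$$\sum_j\|z_{ji}\cdot\xi_j-\xi_j\|^r\le(n+1)^rB^r.$$
We sum over $i$, choose the best $j$ and use H\"older's inequality. This yields
$$\sum_i\|z_{ji}\cdot\xi_j-\xi_j\|\le n(n+1)m^{-1/r}B.$$
So $k\sum_iz_{ji}$ moves $\xi_j$ by at most $k$ times this amount, and it moves $\xi$ by at most $2B$ more.
\end{proof}

\begin{thm}\label{crit}
For every $2<q<\infty$ there is a finitely generated group $G$ which has $FL_p$ for all $1<p<q$, and which acts by affine isometries with unbounded orbits on $\ell_p$ for all $q<p<\infty$. In particular $G$ has {\rm(T)} and $p_G=q$.
\end{thm}

\begin{proof}
Let $E$ be the space of real functions on $\N\times\N$ supported on finitely many rows. Let $\cl D$ be the group of signed permutations of $\N\times\N$ that are trivial outside finitely many rows. Fix $e\in E$ which takes the value $2^{-k}$ exactly $\lfloor2^{kq}\rfloor$ times for each $k\ge0$, and vanishes elsewhere. Put $x_\omega=w_\omega e$ on $A$ and $x_\omega=0$ off $A$.

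For $y\in E^\Omega$, we now write $y\prec x$ if, for all $\omega$, each value $t>0$ is taken by $|y_\omega|$ at most as often as by $x_\omega$. In that case, placing the missing values in an empty row, we find $y'$ with $y\pm y'\in\cl D^\Omega x$. Thus
\begin{equation}\label{twob}
y\prec x\ \Longrightarrow\ 2y=g_1x+g_2x\ \text{ for some }g_1,g_2\in\cl D^\Omega.
\end{equation}
Let $\gamma\in\Gamma_+$. Since the weights are powers of $2$, \eqref{w} gives $2^{-s}\gamma x\prec x$ for a large integer $s$. Hence $\gamma x\in V(\cl D^\Omega)$.

We claim that $x$ is $[2,q)$-dominant. As $-1\in\cl D$, any $y\in V(\cl D^\Omega)$ can be written $y=y_1+\cdots+y_n$ with $y_i=h_ix$ and $h_i\in\cl D^\Omega$. Put $y_0=0$. For an integer $s\ge1$ let $m=\lfloor2^{sq}\rfloor$. Choose $k_1,\ldots,k_m\in\cl D^\Omega$ which, at each $\omega$, move the finitely many rows supporting $y_1,\ldots,y_n$ to $m$ disjoint sets of rows. Let $z_{ji}=2^{1-s}k_jy_i$. Since $m\lfloor2^{kq}\rfloor\le\lfloor2^{(k+s)q}\rfloor$, we have
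$$\tfrac12(z_{1i_1}+\cdots+z_{mi_m})\prec x\qquad\text{for all }i_1,\ldots,i_m.$$
Let $F_y$ consist of the $h_i$ and, for all $s$, of the $k_j$ and the elements that \eqref{twob} provides for these relations.

Let $H\supset F_y$. Then $y$ and the $z_{ji}$ belong to $V(H)$. If $\rho$ is an $H$-invariant $L_r$-length on $V(H)$, then Lemma \ref{cot} applies with $B=2\rho(x)$. As $k_jy=2^{s-1}\sum_iz_{ji}$, we find for some $j$
$$\rho(y)=\rho(k_jy)\le\Big(4+n(n+1)\,2^s\lfloor2^{sq}\rfloor^{-1/r}\Big)\rho(x).$$
For $r<q$, letting $s\to\infty$ gives $\rho(y)\le4\rho(x)$, and the claim is proved.

The group $G=V\rtimes L$ of Proposition \ref{machine} has $FL_r$ for $2\le r<q$. So it has (T), and by \cite{BFGM} it has $FL_p$ for $1<p\le2$ as well. For $p>q$ we have $e\in\ell_p$, hence $V\subset\ell_p(I\times\N\times\N)$ by \eqref{w}. On this space $L$ acts by signed permutations and $V\ne0$ acts by translations.
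\end{proof}

\section{The Mazur maps and the Schatten classes}\label{s4}

The vector $x$ of \S\ref{s2} is in $L_p$ but not in $L_2$, which cannot happen in $S_p$ when $p<2$. We now check that there is indeed no counterexample in $S_p$. Call a linear isometry of $S_p$ \emph{spatial} if it has the form $y\mapsto uyv$ or $y\mapsto u\,{}^t\!y\,v$ with $u,v$ unitary. By Arazy \cite{Ar}, all surjective complex linear isometries of $S_p$ are spatial when $1\le p\ne2$.

Spatial isometries commute with the Mazur maps $M_{p,q}(u|y|)=u|y|^{p/q}$, where $u|y|$ is a polar decomposition. By \cite[Theorem 4.1]{PR}, these maps are H\"older between the unit spheres for all $0<p,q<\infty$. (If one does not need explicit bounds, the uniform continuity proved in \cite{Ra} is enough below.) For $p>1$ the next result can also be deduced from the spectral gap, compare \cite{Ol,MS}. For $p<1$ averaging is unavailable, and absorption takes its place.

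\begin{thm}\label{sp}
Let $0<p<2$. Every affine action of a countable Kazhdan group on $S_p$ whose linear part $\pi$ consists of spatial isometries has a fixed point.
\end{thm}

\begin{proof}
Fix a finite generating set $\Sigma$. For $y\in S_p$, put
$$\partial(y)=\max_{g\in\Sigma}\|y-\pi(g)y\|_p,\qquad|||y|||=\inf\{\|y-c\|_p\mid c\in S_p\text{ is $\pi$-invariant}\}.$$
Suppose $\|y\|_p=1$ and $\partial(y)\le\vp$. Then $\Sigma$ moves $M_{p,2}(y)$ by $O(\vp^\gamma)$ for some $\gamma>0$. By (T), for small $\vp$ this vector is within $O(\vp^\gamma)$ of an invariant unit vector of $S_2$. Applying $M_{2,p}$, we get $|||y|||\le\frac12$ once $\vp$ is small enough. For such an $\vp$, homogeneity gives
$$\forall y\in S_p\qquad|||y|||\le\tfrac12\|y\|_p+\vp^{-1}\partial(y).$$
We apply this to $y-c$, take the infimum over the invariant $c$ and absorb. The result is
\begin{equation}\label{gap}
|||y|||\le2\vp^{-1}\partial(y).
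\end{equation}

The affine action extends to $S_2\supset S_p$, where it has a fixed point $x$. Thus $x-\pi(g)x=b(g)\in S_p$. For $t>0$ let $\phi_t(y)=yy^*y(y^*y+t^2)^{-1}$. This map commutes with $\pi$ and sends $S_r$ into $S_{r/3}$. For self-adjoint $y$,
$$\phi_t(y)=y-\frac{t^2}2\big((y+it)^{-1}+(y-it)^{-1}\big).$$
So the resolvent identity gives $\|\phi_t(y)-\phi_t(y')\|_p\le C_p\|y-y'\|_p$, with $C_p$ independent of $t$. This extends to all bounded $y,y'$ by passing to $\left[\begin{smallmatrix}0&y\\y^*&0\end{smallmatrix}\right]$.

Fix $k$ with $2\cdot3^{-k}\le p$, and let $x_t\in S_p$ be the image of $x$ under the $k$-th iterate of $\phi_t$. Then $x_t\to x$ in $S_2$ as $t\to0$, and $\partial(x_t)\le C_p^k\max_\Sigma\|b(g)\|_p$. By \eqref{gap} there are invariant elements $c_t$ such that $x_t-c_t$ is bounded in $S_p$, hence in $S_2$. A weak cluster point in $S_2$ has the form $x-c$ with $c$ invariant, so it is a fixed point. It lies in $S_p$, because its finite dimensional compressions are bounded in $S_p$.
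\end{proof}

\begin{cor}
Let $1\le p<2$. Let $M$ be an infinite dimensional factor with separable predual which is infinite or injective. All complex affine isometric actions of countable Kazhdan groups on $L_p(M)$ have a fixed point iff $M$ is of type {\rm I}.
\end{cor}

\begin{proof}
Type I is covered by Theorem \ref{sp}. The injective ${\rm II}_1$ factor is $R$ by Connes' theorem, and it is covered by Theorem \ref{main}(i). In the remaining cases $M\simeq B(\ell_2)\bar\otimes M$, and by \cite[Theorem 11.1]{HS} $M$ has a faithful normal state whose centralizer is of type ${\rm II}_1$. This centralizer contains a unital copy of $R$. Hence $M$ contains $M_0=B(\ell_2)\bar\otimes R$ as the range of a faithful normal conditional expectation. Then $L_p(M_0)$ embeds isometrically in $L_p(M)$ as an $M_0$-bimodule \cite[\S2]{JX}. The formula in Theorem \ref{main}(ii) therefore defines an action on $L_p(M)$ in which $g_0$ is a non-zero translation.
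\end{proof}

\begin{rem}
We do not know for which non-injective ${\rm II}_1$ factors the fixed point property holds. Nor do we know whether an infinite Kazhdan group can act properly on a non-commutative $L_p$-space with $p<2$.
\end{rem}

\end{document}
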